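\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}

\begin{document}

\title{L\'epingle's inequality at the critical exponent characterizes martingale cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60G46, 46B09, 42B25, 47D07}

\begin{abstract}
Let $2<q<\infty$. We prove that L\'epingle's $q$-variation inequality holds for martingales with values in a Banach space $X$ if and only if $X$ has martingale cotype $q$. Since the work of Pisier and Xu (1988), the inequality was known for general $X$ only with a variation exponent strictly larger than the cotype. We also obtain the corresponding characterization of martingale type $r<2$. As a consequence we determine the Banach spaces for which the $q$-variation is $L^p$-bounded for symmetric diffusion semigroups, for averages, for truncated Hilbert transforms, and for the heat, Poisson and conjugation operators of the inverse Gaussian setting.
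\end{abstract}

\maketitle

\section{Introduction}

A variational inequality bounds all the fluctuations of a family of operators at once, and so it is a quantitative form of almost everywhere convergence. The model is L\'epingle's inequality for martingales (\cite{Le}). Bourgain (\cite{Bo2}) brought it into ergodic theory, and the variational estimates for averages (\cite{JKRW}, \cite{JSW}), singular integrals (\cite{CJRW}) and semigroups (\cite{JR}, \cite{LX}) were built on it. In this paper we determine the Banach spaces in which this inequality and its main consequences hold.

Let $X$ be a Banach space, which we may take to be real, and let $1\le q<\infty$. The $q$-variation of a function $g:\mathbb I\to X$, $\mathbb I\subset\R$, is
$$V_q(g)=V_q(g;\mathbb I)=\sup_{t_0<\dots<t_m,\ t_j\in\mathbb I}\Big(\sum_{j=1}^{m}\|g(t_j)-g(t_{j-1})\|^q\Big)^{1/q}.$$
For a family of operators $\{L_t\}_{t>0}$ we denote by $V_q(\{L_t\})(f)(x)$ the $q$-variation of $t\mapsto L_tf(x)$. An $L^p$-bound for $V_q(\{L_t\})$ means a bound that is uniform over finite sets of parameters. When $L_tf(x)$ is continuous in $t$, monotone convergence gives the same bound for the whole family.

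The space $X$ has \emph{martingale cotype} $q\in[2,\infty)$, respectively \emph{martingale type} $r\in(1,2]$, if all finite $X$-valued martingales $\{f_i\}_{i=0}^m$ satisfy
\begin{equation}\label{cotype}
\sum_{i=1}^m\E\|f_i-f_{i-1}\|^q\le C\,\E\|f_m\|^q,\quad\text{respectively}\quad \E\|f_m-f_0\|^r\le C\sum_{i=1}^m\E\|f_i-f_{i-1}\|^r.
\end{equation}
By Pisier's theorem (\cite{Pi1}), these conditions say that $X$ has an equivalent norm whose modulus of convexity is of power type $q$, respectively whose modulus of smoothness is of power type $r$.

L\'epingle proved that scalar martingales satisfy
\begin{equation}\label{lep}
\|V_q(\{f_i\})\|_{L^p}\le C\sup_i\|f_i\|_{L^p_X}
\end{equation}
for $1<p<\infty$ and $q>2$. The inequality fails for $q=2$ (see \cite{Qi}). For $X$-valued martingales, \eqref{lep} forces martingale cotype $q$. Pisier and Xu (\cite{PX}) proved that \eqref{lep} holds when $X$ has martingale cotype $q_0$ for some $q_0<q$.

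The same gap between the necessary and the sufficient condition runs through the later vector-valued theory. It appears for averages and the Hilbert transform in the work of Hong and Ma (\cite{HM}) and of Hong, Liu and Ma (\cite{HLM}), and for diffusion semigroups in \cite{HM} and \cite[Remark 4]{Xu}. It appears in the inverse Gaussian setting in the work of Almeida and Betancor (\cite[Theorems 1.2 and 1.5]{AB}), which was our starting point.

At $q_0=q$ the best result we know of is the jump inequality of Mirek, Stein and Zorin-Kranich (\cite[Theorem 1.3]{MSZ}). It bounds $\lambda N_\lambda^{1/q}$ in $L^p$ for each fixed $\lambda$, where $N_\lambda$ is the number of jumps of size at least $\lambda$. The scalar case suggests that nothing more can be true at the endpoint. Our main result shows that $q=2$ is in fact the only exception.

\begin{thm}\label{th1}
Let $2<q<\infty$ and $1<p<\infty$. A Banach space $X$ has martingale cotype $q$ if and only if there exists $C>0$ such that \eqref{lep} holds for every $X$-valued martingale. In that case we also have
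$$\PP\big(V_q(\{f_i\})>u\big)\le\frac Cu\sup_i\|f_i\|_{L^1_X},\qquad u>0.$$
\end{thm}

For $X=L^q$ and $p=q$ this follows from the scalar inequality and Fubini's theorem. That argument is already unavailable for the Schatten class $S^q$. Nor can the theorem be obtained by adding up jump inequalities. Indeed, if $\varepsilon_j$ are random signs and $e_j$ is the unit vector basis of $\ell^q$, the martingale $m^{-1/q}\sum_{j\le i}\varepsilon_je_j$, $0\le i\le m$, has $\lambda^qN_\lambda\sim1$ for all $m^{-1/q}\le\lambda\le1$.

We argue by duality instead. On each interval of a sparse family of stopping intervals we choose a functional that detects the increment of the martingale and annihilates one vector known at the beginning of the interval. This single linear condition controls the sums of the chosen functionals at all scales. The choice is impossible only when the increment is almost parallel to that vector. Such intervals turn out to be summable over all scales together (Proposition \ref{pred}).

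Pisier and Xu also bounded the $r$-variation of a martingale in terms of its differences when $X$ has martingale type $r_0>r$. This endpoint holds too, and it is easier.

\begin{thm}\label{th2}
Let $1<r<2$. A Banach space $X$ has martingale type $r$ if and only if there exists $C>0$ such that every $X$-valued martingale satisfies
$$\E\,V_r(\{f_i\})^r\le C\sum_{i\ge1}\E\|f_i-f_{i-1}\|^r.$$
\end{thm}

We now turn to harmonic analysis. A symmetric diffusion semigroup on a $\sigma$-finite space $\Omega$ is a semigroup $\{T_t\}_{t>0}$ of positive contractions of every $L^p(\Omega)$, $1\le p\le\infty$, which is selfadjoint and strongly continuous on $L^2(\Omega)$ and satisfies $T_t1=1$. If $m-1<\alpha<m$ with $m\in\mathbb N$, we use the Weyl derivative
$$\partial_t^\alpha g(t)=\frac1{\Gamma(m-\alpha)}\int_0^\infty g^{(m)}(t+s)s^{m-\alpha-1}\,ds.$$

The inverse Gaussian measure on $\R^n$ is $d\gamma_{-1}=\pi^{n/2}e^{|x|^2}dx$. The heat and Poisson semigroups of $\mathcal A=-\frac12\Delta-x\cdot\nabla$ are
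\begin{equation}\label{mehler}
T^{\mathcal A}_tf(x)=\int_{\R^n}f\big(e^tx+\sqrt{e^{2t}-1}\,z\big)\frac{e^{-|z|^2}}{\pi^{n/2}}\,dz,\qquad
P^{\mathcal A}_tf=\int_0^\infty T^{\mathcal A}_{t^2/4u}f\,\frac{e^{-u}}{\sqrt{\pi u}}\,du.
\end{equation}
Both are symmetric diffusion semigroups on $(\R^n,\gamma_{-1})$. We also consider the averages $\mathcal M_tf(x)=\frac1t\int_0^tf(x+s)\,ds$ on $\R$.

\begin{thm}\label{th3}
Let $2<q<\infty$, $1<p<\infty$ and $n\ge1$. For a Banach space $X$ the following are equivalent.
\begin{enumerate}
\item[(a)] $X$ has martingale cotype $q$.
\item[(b)] For every $\alpha\ge0$ and every symmetric diffusion semigroup, $V_q(\{t^\alpha\partial_t^\alpha T_t\})$ is bounded from $L^p_X(\Omega)$ into $L^p(\Omega)$, with a bound depending only on $X,p,q,\alpha$.
\item[(c)] $V_q(\{T_t^{\mathcal A}\})$ is bounded from $L^p_X(\R^n,\gamma_{-1})$ into $L^p(\R^n,\gamma_{-1})$.
\item[(d)] $V_q(\{P_t^{\mathcal A}\})$ is bounded from $L^p_X(\R^n,\gamma_{-1})$ into $L^p(\R^n,\gamma_{-1})$.
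\item[(e)] $V_q(\{\mathcal M_t\})$ is bounded from $L^p_X(\R)$ into $L^p(\R)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Let $X$ have martingale cotype $q\in(2,\infty)$ and let $1<p<\infty$. For every measure preserving transformation $\vartheta$ of a $\sigma$-finite space $\Omega$,
$$\Big\|V_q\Big(\Big\{\frac1m\sum_{i=0}^{m-1}f\circ\vartheta^i\Big\}_{m\ge1}\Big)\Big\|_{L^p(\Omega)}\le C\|f\|_{L^p_X(\Omega)}.$$
\end{cor}

Finally, let $\mathcal H_tf(x)=\frac1\pi\int_{|y|>t}f(x-y)\frac{dy}y$ be the truncated Hilbert transforms, and let $\mathcal C^{\mathcal A}_{i,t}f=\int_t^\infty\partial_{x_i}P_s^{\mathcal A}f\,ds$ be the conjugation operators introduced in \cite{AB}. We recall that $X$ has the UMD property exactly when the Hilbert transform $\mathcal H$ is bounded on $L^p_X(\R)$ (\cite{Bo1}, \cite{Bu}).

\begin{thm}\label{th4}
Let $2<q<\infty$, $1<p<\infty$ and $n\ge1$. For a Banach space $X$ the following are equivalent.
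\begin{enumerate}
\item[(a)] $X$ has the UMD property and martingale cotype $q$.
\item[(b)] $V_q(\{\mathcal H_t\})$ is bounded from $L^p_X(\R)$ into $L^p(\R)$.
\item[(c)] $V_q(\{\mathcal C_{i,t}^{\mathcal A}\})$ is bounded from $L^p_X(\R^n,\gamma_{-1})$ into $L^p(\R^n,\gamma_{-1})$ for $i=1,\dots,n$.
\end{enumerate}
\end{thm}

Theorems \ref{th1} and \ref{th2} are proved in Section 2. In Section 3 the other statements are deduced from Theorem \ref{th1} by known methods. Their new content is that martingale cotype $q$ is sufficient. The letters $c$ and $C$ stand for positive constants whose values may vary.

\section{Proofs of Theorems \ref{th1} and \ref{th2}}

\subsection{An auxiliary result on smooth norms}
Let $1<r<2$ and $K\ge1$. We call a finite-dimensional normed space \emph{$(r,K)$-smooth} if
$$\|\xi+\eta\|^r+\|\xi-\eta\|^r\le2\|\xi\|^r+K\|\eta\|^r$$
for all $\xi,\eta$. The convex function $\Psi=\|\cdot\|^r$ is then of class $C^1$, and
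\begin{equation}\label{smooth}
\Psi(\xi+\eta)\le\Psi(\xi)+\langle\eta,\nabla\Psi(\xi)\rangle+K\|\eta\|^r.
\end{equation}
We use Pisier's renorming theorem, together with the duality between convexity and smoothness, in the following form (\cite{Pi1}, \cite[Chapter 10]{Pi2}).
\begin{itemize}
\item If $X$ has martingale type $r$, then for some equivalent norm and some $K$ all its finite-dimensional subspaces are $(r,K)$-smooth.
\item If $X$ has martingale cotype $q$, then for some equivalent norm and some $K$ the duals of all its finite-dimensional subspaces are $(r,K)$-smooth, with $r=q/(q-1)$.
\end{itemize}

In an $(r,K)$-smooth space let $e(\xi)$ be the gradient of the norm at $\xi\ne0$. It is a unit vector of the dual space. We put $e(0)=0$ and
$$\kappa=\frac1{9K},\qquad D(\xi,s)=\big(\|\xi\|-s^{1/r}\big)_+,\quad s\ge0.$$
In the next lemma it is important that the linear term does not depend on $\zeta$ or $b$.

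\begin{lem}\label{barrier}
Let $a>0$, $s\ge0$, $0\le b\le a$, $\|\zeta\|\le2a^{1/r}$ and $\|\eta\|\le\kappa a^{1/r}$. For any $\xi$ write
$$D_0=D(\xi,s),\qquad D_1=D(\xi+\zeta,s+b),\qquad D_2=D(\xi+\zeta+\eta,s+b+a).$$
\begin{enumerate}
\item[(i)] If $D_0>4a^{1/r}$, then $D_2\le(D_1+\langle\eta,e(\xi)\rangle)_+$.
\item[(ii)] In all cases, $D_2^2\le D_1^2+2D_0\langle\eta,e(\xi)\rangle+57a^{2/r}$.
\end{enumerate}
\end{lem}

\begin{proof}
By homogeneity we take $a=1$. Put $h=\langle\eta,e(\xi)\rangle$, so that $|h|\le1$.

Suppose that $D_0>4$. Then $\|\xi\|^r\ge s+4\ge s+b+1$. The vector $v=\zeta+\eta/\kappa$ has norm at most $3$. By \eqref{smooth} and the concavity of $u^{1/r}$,
$$\|\xi+v\|\le\|\xi\|+\langle v,e(\xi)\rangle+\frac{9K}r\|\xi\|^{1-r}.$$
Also $\|\xi+\zeta\|\ge\|\xi\|+\langle\zeta,e(\xi)\rangle$. By the convexity of the norm,
\begin{align*}
\|\xi+\zeta+\eta\|-\|\xi+\zeta\|&\le\kappa\big(\|\xi+v\|-\|\xi+\zeta\|\big)\le h+\frac1r\|\xi\|^{1-r}\\
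&\le h+(s+b+1)^{1/r}-(s+b)^{1/r}.
\end{align*}
This proves (i). Since $|D_1-D_0|\le3$, we also get $D_2^2\le(D_1+h)^2\le D_1^2+2D_0h+7$.

If $D_0\le4$, then $D_2\le7$ and $2D_0h\ge-8$, so (ii) holds again.
\end{proof}

\subsection{An auxiliary result on predictable functionals}\label{setting}
In this subsection and the next one, $2<q<\infty$ and $r=q/(q-1)$. The space $X$ is finite-dimensional, $X^*$ is $(r,K)$-smooth, and the first inequality in \eqref{cotype} holds with constant $K$. We consider a continuous $X$-valued martingale $\{M_t\}_{0\le t\le1}$ with $\|M_t\|\le1$, relative to a filtration $\{\F_t\}$ satisfying the usual conditions. All constants depend only on $q$ and $K$.

We use a nested version of the stopping times of \cite{PX} and \cite{Bo2}. Fix $N\ge2$, and put $\lambda_k=2^{-k}$ and $\tau_0^k=0$ for $0\le k\le N$. Starting from the finest level, define
\begin{align*}
\tau^N_{j+1}&=1\wedge\inf\{t>\tau_j^N:\ \|M_t-M_{\tau_j^N}\|\ge\lambda_N\},\\
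\tau^k_{j+1}&=1\wedge\inf\{\tau_i^{k+1}:\ \tau_i^{k+1}>\tau_j^k,\ \|M_{\tau_i^{k+1}}-M_{\tau_j^k}\|\ge\lambda_k\},\qquad 1\le k<N,
\end{align*}
and $\tau^0_j=1$ for $j\ge1$. These are stopping times, and on each path they equal $1$ for large $j$.

The \emph{intervals of level $k$} are the intervals $J=[J_-,J_+]=[\tau_j^k,\tau_{j+1}^k]$ with $\tau_j^k<1$. An interval always carries its label $(k,j)$. Sums over $J$ are sums over labels, and the terms with $\tau_j^k=1$ are zero. We write $\lambda_J=\lambda_k$ and $\Delta_J=M_{J_+}-M_{J_-}$. Each level refines the preceding one, and $I\prec J$ means that $I\subset J$ and $I$ has larger level than $J$. The only interval of level $0$ is denoted by $R$.

We call $J$ \emph{complete} if $J_+<1$. Downward induction on the level gives
\begin{equation}\label{osc}
\sup_{t\in J}\|M_t-M_{J_-}\|\le2\lambda_J,\qquad\text{and}\qquad\|\Delta_J\|\ge\lambda_J\ \text{ if $J$ is complete.}
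\end{equation}

Let $J$ have level $k$, let $\sigma\in J$ be a stopping time, and let $l\ge k$. Denote by $n_l$ the number of intervals $I\subset J$ of level $l$ with $I_+>\sigma$. Then
\begin{equation}\label{count}
\E[n_l\mid\F_\sigma]\le C\,2^{q(l-k)}.
\end{equation}
Indeed, all but at most two of these intervals are complete and contained in $[\sigma,J_+]$. It therefore suffices to apply \eqref{cotype} to the martingales $\{1_F(M_{(\tau_i^l\vee\sigma)\wedge J_+}-M_\sigma)\}_{i}$, $F\in\F_\sigma$, which are bounded by $4\lambda_k$. In particular, the total number of intervals is integrable. This justifies the interchanges of sums and expectations below.

By \eqref{count}, $\E\sum_J\lambda_J^q\le C$ when the sum runs over one level. If we only count increments that are detected by a functional chosen in advance, we can sum over all levels.

\begin{prop}\label{pred}
For each $J\ne R$ let $x_J^*$ be an $\F_{J_-}$-measurable element of the unit ball of $X^*$. Then
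$$\E\sum_{J\ne R}\lambda_J^q\,1_{\{|\langle x_J^*,\Delta_J\rangle|\ge\lambda_J/2\}}\le C.$$
\end{prop}

\begin{proof}
Throughout the proof $J\neq R$. Consider the scalar martingales
$$Y_J(t)=\lambda_J^{-1}\langle x_J^*,M_{t\wedge J_+}-M_{t\wedge J_-}\rangle,$$
which satisfy $|Y_J|\le2$. Let $v_J(t)=\E[Y_J(1)^2\mid\F_t]-Y_J(t)^2$, in its right-continuous version. Then $0\le v_J\le4$ and $v_J(t)=0$ for $t\ge J_+$. Put $v_J^*=\sup_{t\ge J_-}v_J(t)$. We shall prove that
\begin{equation}\label{claim}
\E\Sigma\le C\varepsilon^{-3q},\qquad\text{where }\ \Sigma=\sum_J\lambda_J^q1_{\{v_J^*>\varepsilon^2\}},\quad0<\varepsilon<2.
\end{equation}

This suffices. Square brackets will denote quadratic variation and covariation. For every stopping time $\tau$, conditioning first on $\F_{\tau\vee J_-}$ gives $\E\big[[Y_J]_1-[Y_J]_\tau\mid\F_\tau\big]\le\E[v_J^*\mid\F_\tau]$. The Garsia--Neveu lemma (\cite[VI.99]{DM}) then yields $\E[Y_J]_1^{2q}\le C\,\E(v_J^*)^{2q}$. By the Burkholder--Davis--Gundy inequality,
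$$\PP\big(|Y_J(1)|\ge\tfrac12\big)\le C\,\E|Y_J(1)|^{4q}\le C\int_0^2\varepsilon^{4q-1}\PP(v_J^*>\varepsilon^2)\,d\varepsilon.$$
Multiplying by $\lambda_J^q$, summing, and using \eqref{claim} proves the proposition.

\smallskip
\noindent{\bf (a) A dual martingale.} Fix $\varepsilon$, and let $\delta>0$ be chosen later. Put
$$\sigma_J=J_+\wedge\inf\{t\ge J_-:v_J(t)>\varepsilon^2\}.$$
We call $J$ \emph{active} if $\sigma_J<J_+$, that is, if $v_J^*>\varepsilon^2$. In that case $v_J(\sigma_J)\ge\varepsilon^2$.

By downward induction on the level we define stopping times $\rho_J\in[\sigma_J,J_+]$, scalar martingales $Z_J$ and adapted $X^*$-valued processes $y_J$. Let $\widetilde Z_J(t)=\delta(Y_J(t)-Y_J(t\wedge\sigma_J))$. If $J$ is active, solve pathwise on $[\sigma_J,J_+]$ the linear Stieltjes equation
\begin{equation}\label{ode}
dy_J=-\frac12\,y_J\,d[\widetilde Z_J]-\sum_{I\prec J}y_I\,d[Z_I,\widetilde Z_J],\qquad y_J(\sigma_J)=\lambda_J^{q-1}x_J^*.
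\end{equation}
The solution is continuous and of finite variation. Let $\rho_J$ be the first time at which its total variation reaches $\lambda_J^{q-1}$. If there is no such time, or if $J$ is not active, let $\rho_J=J_+$. Let $\theta_J$ be the total variation of the solution on $[\sigma_J,\rho_J]$. Finally put $Z_J(t)=\widetilde Z_J(t\wedge\rho_J)$, and set $y_J=0$ outside $[\sigma_J,\rho_J)$. Thus $\|y_J\|\le2\lambda_J^{q-1}$. We define
$$\xi_t=\sum_J\int_0^ty_J\,dZ_J.$$

\smallskip
\noindent{\bf (b) The upper bound.} We claim that
\begin{equation}\label{upper}
\E\|\xi_1\|^r\le K\,\E\Sigma.
\end{equation}
Let $\widetilde\Psi$ be the convolution of $\Psi=\|\cdot\|_{X^*}^r$ with an even, smooth, compactly supported probability density. It is smooth and convex, it satisfies \eqref{smooth}, its derivatives grow at most polynomially, and $\widetilde\Psi\ge\Psi$. Moreover $\widetilde\Psi(0)$ can be made arbitrarily small. With independent standard Gaussian variables $g_1,\dots,g_N$, define the deterministic function
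$$G(\xi,y^1,\dots,y^N)=\E_g\,\widetilde\Psi\Big(\xi+\sum_{k=1}^Ng_ky^k\Big)\ge\|\xi\|^r.$$
Let $\Gamma$ be its Hessian in the variable $\xi$. By Gaussian integration by parts, the derivative of $G$ with respect to $y^k$ in a direction $w$ equals $\Gamma(y^k,w)$.

Let $y^k$ and $Z^k$ be the sums of the $y_J$ and of the $Z_J$ over level $k$. Between the finitely many times $\sigma_J,\rho_J$ we have
$$d\xi=\sum_ky^k\,dZ^k,\qquad dy^k=-\frac12y^k\,d[Z^k]-\sum_{l>k}y^l\,d[Z^l,Z^k].$$
So in It\^o's formula for $U_t=G(\xi_t,y^1_t,\dots,y^N_t)$ the continuous finite variation term is
$$\frac12\sum_{k,l}\Gamma(y^k,y^l)\,d[Z^k,Z^l]+\sum_k\Gamma(y^k,dy^k)=0.$$

At a jump time, some of the vectors $y^k$ are first replaced by $0$. By Jensen's inequality this does not increase $G$. Then some zero vectors are replaced by $\lambda_J^{q-1}x_J^*$, which happens once for each active $J$. By \eqref{smooth}, each such replacement increases $G$ by at most $K\lambda_J^{(q-1)r}\E|g_1|^r\le K\lambda_J^q$. We treat time $0$ as a jump from the zero vectors. Hence
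$$0\le U_t\le\widetilde\Psi(0)+L_t+K\Sigma$$
for a local martingale $L$ with $L_0=0$. Since $\Sigma$ is integrable, Fatou's lemma gives $\E L_1\le0$, and \eqref{upper} follows.

\smallskip
\noindent{\bf (c) The vectors $y_J$ move little.} Fix $J$ of level $k$. Write $\sigma=\sigma_J$, $\rho=\rho_J$ and $\E_\sigma=\E[\,\cdot\mid\F_\sigma]$. We work on the $\F_\sigma$-measurable event that $J$ is active. For $l\ge k$ put $b_l=[Z^l]_{J_+}-[Z^l]_\sigma$. By \eqref{ode} and the Kunita--Watanabe inequality,
$$\theta_J\le2\sum_{l\ge k}\lambda_l^{q-1}\,b_l^{1/2}b_k^{1/2}.$$
An interval $I$ of level $l$ contributes to $b_l$ only on the event $\{I_-<J_+,\ I_+>\sigma\}$, which belongs to $\F_{\sigma\vee I_-}$. Given this $\sigma$-algebra, its expected contribution is at most $4\delta^2$, because $v_I\le4$. So \eqref{count} gives $\E_\sigma b_l\le C\delta^22^{q(l-k)}$. By the Cauchy--Schwarz inequality, and since $q>2$,
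\begin{equation}\label{theta}
\E_\sigma\theta_J\le C\delta^2\lambda_J^{q-1}\sum_{l\ge k}2^{-(l-k)(q/2-1)}\le C_1\delta^2\lambda_J^{q-1}.
\end{equation}
In particular $\PP(\rho<J_+\mid\F_\sigma)\le C_1\delta^2$, and therefore
\begin{equation}\label{var}
\E_\sigma(Y_J(\rho)-Y_J(\sigma))^2=v_J(\sigma)-\E_\sigma v_J(\rho)\ge\varepsilon^2-4C_1\delta^2.
\end{equation}

\smallskip
\noindent{\bf (d) The lower bound.} The variable $\xi^J=\int_0^1y_J\,dZ_J$ is $\F_\rho$-measurable and $\E_\sigma\xi^J=0$. Hence $\E\langle\xi^J,M_1\rangle=\E\langle\xi^J,M_\rho-M_\sigma\rangle$. If $J$ is not active, $\xi^J=0$. If it is active, integration by parts gives
$$\xi^J=\lambda_J^{q-1}Z_J(\rho)\,x_J^*+\int_{(\sigma,\rho)}\big(Z_J(\rho)-Z_J(t)\big)\,dy_J(t).$$
The last integral has norm at most $4\delta\theta_J$, and $\|M_\rho-M_\sigma\|\le4\lambda_J$. By \eqref{theta} and \eqref{var},
\begin{align*}
\E_\sigma\langle\xi^J,M_\rho-M_\sigma\rangle&\ge\delta\lambda_J^q\,\E_\sigma(Y_J(\rho)-Y_J(\sigma))^2-16\delta\lambda_J\E_\sigma\theta_J\\
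&\ge\delta\lambda_J^q(\varepsilon^2-20C_1\delta^2).
\end{align*}
We choose $\delta^2=\varepsilon^2/(40C_1)$ and sum over $J$. By \eqref{upper},
$$c\,\varepsilon^3\,\E\Sigma\le\E\langle\xi_1,M_1\rangle\le\E\|\xi_1\|\le(K\,\E\Sigma)^{1/r}.$$
As $\E\Sigma<\infty$, this is \eqref{claim}.
\end{proof}

\subsection{Proof of Theorem \ref{th1} for bounded continuous martingales}

\begin{prop}\label{bounded}
Under the assumptions of Subsection \ref{setting}, $\E\,V_q(M;[0,1])^q\le C$.
\end{prop}

Controlling a sum in a smooth space by taking each new term in the kernel of a supporting functional is a classical device (compare \cite{Li}). Lemma \ref{barrier} allows us to use one functional for all scales, and to fix it at the beginning of the interval.

\begin{proof}
{\bf (a) A sparse family.} By downward induction on the level, we call $J$ \emph{selected} if it is complete and
$$W_J:=\sum_{I\prec J,\ I\text{ selected}}\lambda_I^q\le\lambda_J^q.$$
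This event belongs to $\F_{J_+}$. Let $W=W_R$ be the total weight of the selected intervals. It is integrable. Every complete interval $J$ is either selected or satisfies $W_J>\lambda_J^q$.

Suppose that $s<t$ and $\|M_t-M_s\|>6\lambda_N$. Choose $2\le k\le N$ with $6\lambda_k<\|M_t-M_s\|\le12\lambda_k$, and $j$ with $\tau_j^k\le s<\tau_{j+1}^k$. By \eqref{osc} we must have $t>\tau_{j+2}^k$. Thus $[s,t]$ contains a complete interval of level $k$, and hence selected intervals of total weight at least $\lambda_k^q$. It follows that, for all $t_0<\dots<t_m$,
$$\sum_i\|M_{t_i}-M_{t_{i-1}}\|^q\,1_{\{\|M_{t_i}-M_{t_{i-1}}\|>6\lambda_N\}}\le12^qW.$$
The supremum of the left side over all partitions increases to $V_q(M)^q$ as $N\to\infty$. So it is enough to prove that $\E W\le C$, uniformly in $N$.

\smallskip
\noindent{\bf (b) The functionals.} Order the intervals by their right endpoints, putting the one of larger level first when these coincide. The predecessors of $J$ are then the intervals $I$ with $I_+\le J_-$ and the intervals $I\prec J$. Following this order we define $\F_{J_+}$-measurable functionals $\eta_J\in X^*$. We use the notation
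$$S_H(t)=\sum_{I\prec H,\ I_+\le t}\eta_I,\qquad W_H(t)=\sum_{\substack{I\prec H,\ I_+\le t\\ I\text{ selected}}}\lambda_I^q,\qquad S_H=S_H(1).$$
Let $\mu=\kappa(2^{q-2}-1)/456>0$. For $J\ne R$ put
$$z_J=M_{J_-}-2\mu\sum_{H\succ J}\lambda_H^{2-q}\,D\big(S_H(J_-),W_H(J_-)\big)\,e\big(S_H(J_-)\big)\in X,$$
where $D$ and $e$ refer to the norm of $X^*$. The ancestor of $J$ of level $k$ starts at the last time $\tau_i^k\le J_-$. Hence $z_J$ is $\F_{J_-}$-measurable.

We divide the selected intervals into three classes:
\begin{itemize}
\item $J\in\mathcal S_1$ if $\|S_J\|>2\lambda_J^{q-1}$;
\item $J\in\mathcal S_2$ if $J\notin\mathcal S_1$ and $\operatorname{dist}(\Delta_J,\R z_J)\le\lambda_J/4$;
\item $J\in\mathcal S_3$ otherwise.
\end{itemize}
For $J\in\mathcal S_3$ the Hahn--Banach theorem provides $\eta_J$ with
\begin{equation}\label{eta}
\|\eta_J\|\le\kappa\lambda_J^{q-1},\qquad\langle\eta_J,z_J\rangle=0,\qquad\langle\eta_J,\Delta_J\rangle\ge\frac\kappa4\lambda_J^q.
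\end{equation}
As $X$ is finite-dimensional, $\eta_J$ can be chosen as a Borel function of $(z_J,\Delta_J)$. For all other intervals we put $\eta_J=0$. Write $W^{(i)}=\sum_{J\in\mathcal S_i}\lambda_J^q$, so that $W=W^{(1)}+W^{(2)}+W^{(3)}$.

\smallskip
\noindent{\bf (c) The class $\mathcal S_2$.} Let $x_J^*$ be a norming functional of $z_J$, chosen as a Borel function of $z_J$. If $J\in\mathcal S_2$, then $\|\Delta_J-uz_J\|\le\lambda_J/4$ for some $u\in\R$. By \eqref{osc}, $\|uz_J\|\ge3\lambda_J/4$, and so $|\langle x_J^*,\Delta_J\rangle|\ge\lambda_J/2$. Proposition \ref{pred} gives $\E W^{(2)}\le C$.

\smallskip
\noindent{\bf (d) The classes $\mathcal S_1$ and $\mathcal S_3$.} Fix an interval $H$. The pair $(S_H,W_H)$ is obtained from $(0,0)$ by adding $(\eta_J,\lambda_J^q)$ for the selected intervals $J\prec H$, in our order. Just before the turn of $J$, the partial sum is
$$\big(S_H(J_-)+S_J,\ W_H(J_-)+W_J\big).$$
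If $J\notin\mathcal S_3$, then $\eta_J=0$ and this step does not increase $D$. If $J\in\mathcal S_3$, Lemma \ref{barrier}(ii) applies with
$$\xi=S_H(J_-),\quad s=W_H(J_-),\quad\zeta=S_J,\quad b=W_J,\quad\eta=\eta_J,\quad a=\lambda_J^q,$$
because $a^{1/r}=\lambda_J^{q-1}$. Therefore $B_H=D(S_H,W_H)^2$ satisfies
$$B_H\le\sum_{J\prec H,\ J\in\mathcal S_3}\Big(2D\big(S_H(J_-),W_H(J_-)\big)\big\langle\eta_J,e(S_H(J_-))\big\rangle+57\lambda_J^{2q-2}\Big).$$
We multiply by $\mu\lambda_H^{2-q}$ and sum over $H$. Since $q>2$,
$$57\mu\sum_{H\succ J}\lambda_H^{2-q}\lambda_J^{2q-2}\le\frac{57\mu}{2^{q-2}-1}\lambda_J^q=\frac\kappa8\lambda_J^q.$$
By the definition of $z_J$ and \eqref{eta},
$$\mu\sum_H\lambda_H^{2-q}B_H\le\sum_{J\in\mathcal S_3}\Big(\langle\eta_J,M_{J_-}-z_J\rangle+\frac\kappa8\lambda_J^q\Big)\le\sum_{J}\langle\eta_J,M_{J_+}\rangle-\frac\kappa8W^{(3)}.$$

If $H\in\mathcal S_1$, then $\|S_H\|>2\lambda_H^{q-1}$ and $W_H^{1/r}\le\lambda_H^{q-1}$, so $\lambda_H^{2-q}B_H\ge\lambda_H^q$. Since $R$ is not selected, the left side is at least $\mu B_R+\mu W^{(1)}$. By optional stopping, $\E\langle\eta_J,M_{J_+}\rangle=\E\langle\eta_J,M_1\rangle$. Hence
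$$\mu\,\E B_R+\mu\,\E W^{(1)}+\frac\kappa8\,\E W^{(3)}\le\E\langle S_R,M_1\rangle\le\E\|S_R\|<\infty.$$
Finally,
$$\|S_R\|\le W^{1/r}+B_R^{1/2}\le W^{1/r}+\mu B_R+\frac1{4\mu}.$$
We cancel $\mu\,\E B_R$ and add the estimate from (c), obtaining $\E W\le C+C(\E W)^{1/r}$. Since $r>1$ and $\E W<\infty$, we conclude that $\E W\le C$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}\label{reduction}
Inequality \eqref{lep} bounds $(\sum_i\|f_i-f_{i-1}\|^q)^{1/q}$ in $L^p$. Such a bound, for one $p\in(1,\infty)$, implies martingale cotype $q$ (\cite{Pi1}, \cite[Chapter 10]{Pi2}).

Conversely, let $X$ have martingale cotype $q$, and renorm it as in Subsection 2.1. It suffices to consider finite martingales $\{f_i\}_{i=0}^m$. Choose increasing finite subalgebras $\mathcal G_i$ of the given filtration such that $\E[f_i\mid\mathcal G_i]=\E[f_m\mid\mathcal G_i]$ approximates $f_i$ in $L^p_X$, or in $L^1_X$ for the weak type inequality. In this way we may assume that the filtration consists of finite algebras, and hence that $X$ is as in Subsection \ref{setting}.

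Such a martingale can be realized on a Brownian filtration. Namely, put $t_i=(i+1)/(m+1)$, and use the Brownian increment on $[t_{i-1},t_i]$ to choose an atom of $\mathcal G_i$ with the correct conditional probabilities. Then $M_t=\E[f_m\mid\F_t]$ is bounded and continuous, and $M_{t_i}=f_i$. Put $M^*=\sup_t\|M_t\|$ and $V(t)=V_q(M;[0,t])$. By Doob's inequalities it suffices to prove
\begin{equation}\label{bdg}
\|V(1)\|_{L^p}\le C\|M^*\|_{L^p},\qquad\|V(1)\|_{L^{1,\infty}}\le C\|M^*\|_{L^{1,\infty}}.
\end{equation}

By Proposition \ref{bounded}, $V(1)$ is finite almost surely. The adapted process $V$ is therefore continuous (\cite[Proposition 5.8]{FV}). For $u,\beta>0$ put
$$\sigma=1\wedge\inf\{t:V(t)>u\},\qquad\tau=1\wedge\inf\{t\ge\sigma:\|M_t-M_\sigma\|>2\beta u\}.$$
Then $V(\sigma)\le u$, and $F=\{\sigma<1\}=\{V(1)>u\}$ belongs to $\F_\sigma$. On the event $\{V(1)>2u,\ M^*\le\beta u\}$ we have $\tau=1$ and $V_q(M;[\sigma,\tau])>u$. If $\PP(F)>0$, apply Proposition \ref{bounded} under $\PP(\,\cdot\mid F)$ to the martingale $(M_{(\sigma+t)\wedge\tau}-M_\sigma)/(2\beta u)$. This gives
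$$\PP\big(V(1)>2u,\ M^*\le\beta u\big)\le C\beta^q\,\PP\big(V(1)>u\big).$$
The same inequality holds for the truncations of $V(1)$ at any height. Take $\beta$ small, and either integrate against $u^{p-1}du$ or multiply by $u$ and take the supremum. This yields \eqref{bdg}. \qed

\subsection{Proof of Theorem \ref{th2}}
The inequality implies martingale type $r$ because $\|f_m-f_0\|\le V_r(\{f_i\})$. For the converse we may assume, as in Subsection \ref{reduction}, that $X$ is $(r,K)$-smooth and that $\{f_i\}_{i=0}^m$ takes finitely many values. Put $d_i=f_i-f_{i-1}$ and $a_i=\kappa^{-r}\|d_i\|^r$.

Let $\chi(u)=u_+^2$ for $u\le1$ and $\chi(u)=2u-1$ for $u\ge1$. Then $\chi(u+h)\le\chi(u)+\chi'(u)h+2\chi(|h|)$. For $\lambda>0$ and $D_0=D(\xi,s)$ we have
\begin{equation}\label{huber}
\chi\Big(\frac{D(\xi+d_i,s+a_i)}\lambda\Big)\le\chi\Big(\frac{D_0}\lambda\Big)+\chi'\Big(\frac{D_0}\lambda\Big)\frac{\langle d_i,e(\xi)\rangle}\lambda+C\chi\Big(\frac{\|d_i\|}\lambda\Big).
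\end{equation}
If $D_0>4\|d_i\|/\kappa$, this follows from Lemma \ref{barrier}(i) with $\zeta=0$ and $b=0$. Otherwise every term is $O(\chi(\|d_i\|/\lambda))$.

For $\lambda\in2^{\Z}$ let $\tau_0=0$ and $\tau_{j+1}=m\wedge\inf\{i>\tau_j:\|f_i-f_{\tau_j}\|>\lambda\}$. Put
$$w_{\lambda,j}=\lambda^r\chi\Big(\lambda^{-1}D\Big(f_{\tau_{j+1}}-f_{\tau_j},\sum_{\tau_j<i\le\tau_{j+1}}a_i\Big)\Big).$$
We sum \eqref{huber} along each interval $(\tau_j,\tau_{j+1}]$. The linear terms are martingale differences. Since $1<r<2$,
$$\E\sum_{\lambda,j}w_{\lambda,j}\le C\sum_i\E\sum_{\lambda\in2^\Z}\lambda^r\chi(\|d_i\|/\lambda)\le C\sum_i\E\|d_i\|^r.$$

Suppose now that $s<t$, $4\lambda<\|f_t-f_s\|\le8\lambda$ and $\tau_j\le s<\tau_{j+1}$. Then $\tau_{j+1}\le t$ and $\|f_{\tau_{j+1}}-f_s\|\le2\lambda+\|d_{\tau_{j+1}}\|$. So either $\|d_{\tau_{j+1}}\|>\lambda$, or else $\tau_{j+2}\le t$ and $\|f_{\tau_{j+2}}-f_{\tau_{j+1}}\|>\lambda$. In the second case either $\sum_{s<i\le t}a_i\ge(\lambda/2)^r$ or $w_{\lambda,j+1}\ge\lambda^r/4$.

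Thus $\|f_t-f_s\|^r$ is at most $C$ times the sum of those $a_i$ and $w_{\lambda,j}$ whose time intervals lie in $(s,t]$. Hence $V_r(\{f_i\})^r\le C\sum_ia_i+C\sum_{\lambda,j}w_{\lambda,j}$, and the theorem follows. \qed

\section{Proofs of Theorems \ref{th3} and \ref{th4} and Corollary \ref{cor}}

We begin with four standard observations.

First, \eqref{lep} extends to finite martingales relative to $\sigma$-finite $\sigma$-algebras. It suffices to split the space into sets of finite measure from the smallest $\sigma$-algebra.

Second, for $g:(0,\infty)\to X$ put $|g|_k=\sup_{[2^k,2^{k+1})}\|g\|+V_q(g;[2^k,2^{k+1}))$. Separating the increments within one dyadic block from the others gives
\begin{equation}\label{blocks}
V_q(g)\le C\Big(\sum_{k\in\Z}|g|_k^q\Big)^{1/q}.
\end{equation}

Third, by Minkowski's inequality an $L^p$-bound for $V_q(\{L_t\})$ passes to every family
\begin{equation}\label{mix}
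\int_0^\infty L_{tv}\,d\nu(v),\qquad t>0,
\end{equation}
where $\nu$ is a finite signed measure.

Fourth, let $\varphi$ have bounded variation on $\R$, vanish at infinity, and satisfy $\int|v|\,|d\varphi(v)|<\infty$. Then
\begin{equation}\label{layer}
\frac1t\int_0^\infty\varphi(s/t)f(x+s)\,ds=-\int_0^\infty\mathcal M_{tv}f(x)\,v\,d\varphi(v),
\end{equation}
and the negative half-line is treated by reflection. So a bound for $V_q(\{\mathcal M_t\})$ passes to the convolutions with $t^{-1}\varphi(\cdot/t)$.

We denote by $P_t$ the classical Poisson semigroup and by $\mathsf M$ the Hardy--Littlewood maximal operator.

\subsection{Proof of Theorem \ref{th3}}
\noindent{\bf (a)$\Rightarrow$(b).} For $\alpha=0$ we follow \cite{JR}. Given $h>0$, Rota's theorem (\cite[Chapter IV]{St}) provides a larger measure space, decreasing $\sigma$-finite $\sigma$-algebras $\mathcal G_j$ and a conditional expectation $\widehat\E$ such that $T_{2jh}f=\widehat\E\,\E[f\mid\mathcal G_j]$. Hence
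$$V_q(\{T_{2jh}f\}_{j\le m})\le\widehat\E\,V_q(\{\E[f\mid\mathcal G_j]\}_{j\le m}).$$
Theorem \ref{th1} gives the bound for finite sets of rational times, and strong continuity gives it for all finite sets.

Let $\alpha=m$ be a positive integer and $g(t)=t^m\partial_t^mT_tf(x)$. By \eqref{blocks} and H\"older's inequality,
$$V_q(g)^q\le C\int_0^\infty\big(\|g(t)\|^q+\|tg'(t)\|^q\big)\frac{dt}t.$$
Xu (\cite[Theorem 2]{Xu}) proved that, under (a) and for every integer $k\ge1$,
$$\Big\|\Big(\int_0^\infty\|t^k\partial_t^kT_tf\|^q\frac{dt}t\Big)^{1/q}\Big\|_{L^p}\le C\|f\|_{L^p_X},$$
with $C$ independent of the semigroup. We apply this with $k=m$ and $k=m+1$.

If $m-1<\alpha<m$, then $t^\alpha\partial_t^\alpha T_t$ has the form \eqref{mix}, with $L_t=t^m\partial_t^mT_t$ and the finite measure $d\nu=\Gamma(m-\alpha)^{-1}v^{-m}(v-1)^{m-\alpha-1}1_{\{v>1\}}dv$.

\smallskip
\noindent{\bf (b)$\Rightarrow$(c)$\Rightarrow$(d).} The first implication is clear. The second follows from \eqref{mehler} and \eqref{mix}.

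\smallskip
\noindent{\bf (a)$\Rightarrow$(e).} As in \cite{JKRW} and \cite{HM}, we compare the averages with the dyadic martingale. Let $E_k$ be the conditional expectation on dyadic intervals of length $2^k$. Put $d_j=E_{j-1}f-E_jf$ and $h_j=\|d_j\|$. The function $h_j$ is constant on dyadic intervals of length $2^j$. By density we may assume that $f=\sum_jd_j$ is a finite sum. Theorem \ref{th1} gives
\begin{equation}\label{dyadic}
\|\{h_j\}\|_{L^p(\ell^q)}\le\|V_q(\{E_kf\})\|_{L^p}\le C\|f\|_{L^p_X}.
\end{equation}
Let $a_{j,k}(x)=|g|_k$, where $g(t)=\mathcal M_td_j(x)-E_kd_j(x)$. By \eqref{blocks},
$$V_q(\{\mathcal M_t\})(f)\le V_q(\{E_kf\})+C\sum_{m\in\Z}\Big(\sum_ja_{j,j-m}^q\Big)^{1/q}.$$
In view of \eqref{dyadic} it suffices to prove that
\begin{equation}\label{decay}
\|\{a_{j,j-m}\}_j\|_{L^p(\ell^q)}\le C2^{-c|m|}\|\{h_j\}\|_{L^p(\ell^q)}.
\end{equation}

Let $j\le k$, so that $E_kd_j=0$. The primitive of $d_j$ that vanishes on $2^j\Z$ is, on each dyadic interval $Q$ of length $2^j$, a tent function of height $2^{j-1}h_j|_Q$. Fix $1<s<\min(p,q)$. Summing over those $Q$ that meet $[x,x+2^{k+1}]$, we get
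$$a_{j,k}(x)\le C2^{j-k}\Big(\sum_Q(h_j|_Q)^q\Big)^{1/q}\le C2^{j-k}\Big(\sum_Q(h_j|_Q)^s\Big)^{1/s}\le C2^{-(k-j)(1-1/s)}\mathsf M(h_j^s)(x)^{1/s}.$$
The Fefferman--Stein maximal inequality in $L^{p/s}(\ell^{q/s})$ gives \eqref{decay} for $m\le0$.

Let $j>k$, so that $E_kd_j=d_j$. Then $a_{j,k}$ vanishes outside the set $G_{j,k}$ of those $x$ for which $[x,x+2^{k+1}]$ meets $2^{j-1}\Z$. Also $a_{j,k}(x)\le C\sup_{[x,x+2^j]}h_j$. Hence
$$a_{j,k}(x)\le C\,1_{G_{j,k}}(x)\,2^{-j}\int_{|y-x|\le2^{j+1}}h_j(y)\,dy.$$
For $k=j-m$, regard the right side as a linear operator acting on arbitrary sequences $\{h_j\}$. By the Fefferman--Stein inequality it is bounded on $L^{p_1}(\ell^q)$ for every $1<p_1<\infty$, uniformly in $m$. On $L^q(\ell^q)$ its norm is at most $C2^{-m/q}$, because $G_{j,j-m}$ has density at most $2^{2-m}$ in every interval of length $2^{j+2}$. Interpolation gives \eqref{decay} for $m>0$.

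\smallskip
\noindent{\bf (d)$\Rightarrow$(a) and (e)$\Rightarrow$(a).} We first show that each hypothesis implies, for some $n$,
\begin{equation}\label{poisson}
\|V_q(\{P_t\})(f)\|_{L^p(\R^n)}\le C\|f\|_{L^p_X(\R^n)}.
\end{equation}
Under (e) this follows from \eqref{layer}, with $n=1$. Under (d), let $f\in C_c(\R^n)\otimes X$ and $f_\varepsilon=f(\cdot/\varepsilon)$. By \eqref{mehler} and dominated convergence, $P^{\mathcal A}_{\varepsilon t}f_\varepsilon(\varepsilon x)\to P_{t/\sqrt2}f(x)$ as $\varepsilon\to0$. Applying (d) to $f_\varepsilon$, changing variables and using Fatou's lemma, we obtain \eqref{poisson}.

It is known that \eqref{poisson} implies (a) (\cite{HLM}, \cite[proof of Proposition 3.1(ii)]{AB}). Here is a short argument. Pointwise,
$$\int_0^\infty\|(P_t-P_{3t})f\|^q\frac{dt}t\le(\log3)\,V_q(\{P_t\})(f)^q.$$
Put $\Phi_t=t\partial_tP_t$. We have $\|\Phi_tg\|\le C\,\mathsf M(\|g\|)$, and the identity of Hyt\"onen and Naor (\cite{HN}, see also \cite{Xu})
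$$\Phi_tf=\sum_{k\ge-1}2^{-k}\,\Phi_{2^kt}\big(P_{2^kt}-P_{3\cdot2^kt}\big)f.$$
The Fefferman--Stein inequality now yields $\|(\int_0^\infty\|\Phi_tf\|^q\frac{dt}t)^{1/q}\|_{L^p}\le C\|f\|_{L^p_X}$. By \cite[Section 5]{MTX}, this inequality characterizes martingale cotype $q$. \qed

\subsection{Proof of Corollary \ref{cor}}
For $\phi\in\ell^p_X(\Z)$ let $f=2\sum_j\phi(j)1_{[j+1/2,\,j+1)}$. If $x\in[j,j+1/2)$ and $m\ge1$ is an integer, then $\mathcal M_mf(x)=\frac1m\sum_{i=0}^{m-1}\phi(j+i)$. So Theorem \ref{th3}(e) gives the result for the shift on $\Z$. Calder\'on's transference principle (\cite{Ca}) gives the general case. \qed

\subsection{Proof of Theorem \ref{th4}}
Let $Q_t=P_t\mathcal H$ be the conjugate Poisson operator on $\R$.

Assume (a). Then \eqref{poisson} holds in every dimension by Theorem \ref{th3}(b), and $\mathcal H$ is bounded on $L^p_X(\R)$. Hence $V_q(\{Q_t\})$ is bounded. The difference $\mathcal H_t-Q_t$ is the convolution with $t^{-1}\varphi(\cdot/t)$, where
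$$\pi\varphi(y)=\frac1y1_{\{|y|>1\}}-\frac y{1+y^2}.$$
Thus (b) follows from Theorem \ref{th3}(e) and \eqref{layer}.

The Riesz transforms $\mathcal R_i$ are also bounded on $L^p_X(\R^n)$, so $V_q(\{P_t\mathcal R_i\})$ is bounded from $L^p_X(\R^n)$ into $L^p(\R^n)$. Almeida and Betancor showed that, for any Banach space $X$, this bound is equivalent to the boundedness of $V_q(\{\mathcal C^{\mathcal A}_{i,t}\})$ from $L^p_X(\R^n,\gamma_{-1})$ into $L^p(\R^n,\gamma_{-1})$ (\cite[Subsection 3.5]{AB}). This gives (c).

The implication (c)$\Rightarrow$(a) is \cite[Theorem 1.5(ii)]{AB}.

Finally assume (b) (compare \cite{HLM}). Since $\mathcal H_tf\to0$ pointwise as $t\to\infty$, the operators $\mathcal H_t$ are uniformly bounded on $L^p_X(\R)$, and $X$ has the UMD property. Moreover,
$$Q_t=\int_0^\infty\mathcal H_{tv}\,\frac{2v\,dv}{(1+v^2)^2},\qquad P_t=-Q_t\mathcal H.$$
Hence \eqref{poisson} holds with $n=1$, and $X$ has martingale cotype $q$. \qed

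\end{document}
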